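\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Stable blow-up from Gevrey data for the 3D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

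\begin{document}
\maketitle

\begin{abstract}
We construct a smooth velocity field of Gevrey class on $\T^3$ whose evolution under the
3D incompressible Euler equations blows up in finite time, and still blows up after every
sufficiently small real-analytic or Gevrey-2 perturbation. There is no boundary, no force,
and no symmetry assumption.\\[2mm]
{\bf keywords:} Euler equations, stable blow-up, Gevrey class, local blow-up criterion
\end{abstract}

\section{Introduction}

We study the motion of an ideal incompressible fluid on the torus $\T^3=(\R/2\pi\mathbb Z)^3$,
\begin{equation}\label{euler}
\partial_tv+(v\cdot\nabla)v=-\nabla p,\qquad \nabla\cdot v=0,\qquad v(\cdot,0)=v_0 .
\end{equation}
A smooth datum has a unique smooth solution on a maximal interval $[0,T)$ (see e.g. \cite{kat}),
and the solution is said to blow up if $T<+\infty$. By the criterion of Beale, Kato and Majda
\cite{bea}, blow-up forces $\int_0^T\|\omega\|_{L^\infty}dt=+\infty$, where $\omega=\curl v$.
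Kozono and Taniuchi \cite{koz} replaced $L^\infty$ by $BMO$. Chae and Wolf \cite[Theorem 1.1]{cw}
localized both results. They showed that a smooth solution with bounded energy in a ball $B(r)$
which satisfies
\begin{equation}\label{cw}
\int_{T-r}^T|\omega(t)|_{BMO(B(r))}\,dt<+\infty
\end{equation}
remains bounded in $W^{2,q}(B(r'))$ as $t\nearrow T$, for all $r'<r$ and $3<q<+\infty$.
One of their motives was to test a computed flow for blow-up at a given point. Such a test
presupposes singularities that survive small changes of the datum.

Stable singularities are known in symmetry classes, either for data of low regularity $C^{1,\alpha}$
(Elgindi \cite{elg}, Elgindi, Ghoul and Masmoudi \cite{egm}) or in the presence of a wall
(Chen and Hou \cite{ch}). For smooth data without boundary, blow-up was obtained recently by
OpenAI \cite{oai} on $\R^3$ (see also the exposition \cite{zhe}) and by Alp\"oge, Buckmaster and
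Coiculescu \cite{abc} on $\T^3$. These solutions are infinite cascades of waves. Each wave is
aimed, with ever increasing accuracy, at the exact flow produced by its predecessors, and the initial
values of the corrections are selected by boundary value problems in time. Thus the datum is
subject to infinitely many adjustments, and its stability is left open (cf. \cite{zhe}).
Moreover, the datum of \cite{abc} belongs to no Gevrey class.

The purpose of this paper is to show that no such adjustment is needed. Recall that $u$ belongs
to the Gevrey class $G^s$ if $\|\partial^\alpha u\|_\infty\le M^{|\alpha|+1}(|\alpha|!)^s$ for some $M$.
We measure perturbations in the norms
\[
\|u\|_\rho=\sum_{\alpha}\frac{\rho^{|\alpha|}}{\alpha!\,|\alpha|!}\|\partial^\alpha u\|_{\infty},\qquad\rho>0 .
\]
A field belongs to $G^2$ if and only if one of these norms is finite.

\begin{thm}\label{main}
There is $s<+\infty$ such that for every $r\in(0,\frac12)$ there exists a divergence free field
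$v_*\in G^s(\T^3)$ with the following property. For every $\rho>0$ there is $\delta>0$ such that,
for every divergence free $u$ with zero mean and $\|u\|_\rho\le\delta$, the solution of \eqref{euler}
with $v_0=v_*+u$ blows up at a time $T\in[\frac12,1]$. The velocity is bounded on $\T^3\times[0,T)$,
its gradient is bounded on $(\T^3\setminus B(r/2))\times[0,T)$, and
\begin{equation}\label{div}
\int_0^T|\omega(t)|_{BMO(B(r))}\,dt=+\infty .
\end{equation}
\end{thm}

\begin{rem}
By Galilean invariance, $v_*+\varepsilon u$ blows up for every divergence free $u\in G^2$ and all
sufficiently small $|\varepsilon|$. This covers real-analytic perturbations as well as compactly
supported ones. To our knowledge, Theorem \ref{main} is the first stability result for the blow-up
of smooth Euler flows without boundary. Already for $u=0$ it improves the data of \cite{oai,abc}
from $C^\infty$ to a Gevrey class.
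\end{rem}

\begin{rem}
The perturbations are smoother than $v_*$, and we do not claim that the blow-up data contain an open
set of $C^\infty(\T^3)$. That would imply blow-up from real-analytic data, which we do not prove.
The index $s$ is a large absolute constant which we have not computed.
\end{rem}

The idea of the proof is to replace aiming by selection. Inside every wave we place a fixed finite
family of exponentially small waves, its children, whose directions form a fine net. The
displacement created by the parent traces a plane curve, and each child corresponds to a line in
that plane. A child is strongly amplified only if its line is almost tangent to the curve near an
inflection point. We show that the amplification increases strictly as the point of tangency
approaches the inflection point, and that every amplified child has an inflection point of its own.
Hence, whatever the perturbation, the first children to become large are able to continue the
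cascade, and they do so before any other wave leaves the range of geometric optics.

Several ingredients are taken from earlier work. Cascades of layers are due to C\'ordoba and
Mart\'{\i}nez-Zoroa \cite{cm} (see also \cite{cmz}). The waves are those of Craik and Criminale
\cite{cc}, localized as in \cite{fv,lh}. The amplification of a wave by the shear of the preceding
one is the mechanism of \cite{oai,abc}. Phases as independent variables are used as in \cite{che},
Gevrey-2 expansions as in \cite{oai}, and the residual is handed from one step to the next as in
\cite{abc}. What is new is the use of inflection points, the selection argument, and a correction
scheme which solves the initial value problem and needs no bound on the pressure Hessian.

The paper is organized as follows. In Section 2 we reduce the equation of a child to a scalar one
and bound its growth. Section 3 describes the almost tangent children, and Section 4 contains the
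selection argument. These three sections concern ordinary differential equations only. In Section 5
we insert a layer of waves into an approximate Euler flow. Theorem \ref{main} is proved in Section 6.
A Gronwall type lemma and the properties of the norms are collected in the appendices.

\section{Plane waves and their scalar equation}

All time intervals lie in $[0,1]$, and $|u(t)|_j=\sum_{i\le j}|\partial_t^iu(t)|/i!$.
The letter $C$ denotes absolute constants. We fix an integer $A$ which is large compared with all
of them. For $P$ sufficiently large, depending on $A$, we set
\[
L=P^A,\qquad G=L^A,\qquad H=G^{20},\qquad \tilde P=H^A ,
\]
and we let $\tilde L,\tilde G,\tilde H$ be the numbers associated with $\tilde P$ in the same way.
Note that $\log\tilde H\le P$.

For a path of matrices $F(t)$ with rows $F^i$ put
\[
\cW(F)=\sum_i\dot F^i\times F^i,\qquad \cE(F)=(\cW(F),\det F).
\]
In Lagrangian variables, \eqref{euler} is Cauchy's system $\cE(\nabla X)=(\curl v_0,1)$,
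$X(0,a)=a$ (see \cite{zf}). The map $\cE$ is affine along rank one directions:
\begin{equation}\label{rank}
\cE(F+V\otimes\xi)=\cE(F)+\cL_{F,\xi}V,\qquad
\cL_{F,\xi}V=\big(\xi\times(F^T\dot V-\dot F^TV),\ V\cdot(\cof F)\xi\big).
\end{equation}
With $g=F^TF$ we have
\begin{equation}\label{Le}
\cL_{F,\xi}(Fe)=\big(\xi\times(g\dot e+\cW(F)\times e),\ (\det F)\,\xi\cdot e\big).
\end{equation}

Accordingly, a \emph{$P$-medium} is a pair $(g,\Omega)$, where $g(t)$ is a $C^4$ path of symmetric
matrices with $|g|_4\le P$ and $g\ge P^{-1}$, and $\Omega\in\R^3$ is constant with $|\Omega|\le P$.
A \emph{wave} with unit direction $\xi$ is a nonzero solution $e(t)\in\xi^\perp$ of
\begin{equation}\label{wave}
g\dot e+\Omega\times e=\Lambda(t)\xi ,
\end{equation}
where $\Lambda$ is a scalar function. Its \emph{seed} is $\sigma=(\Omega\cdot\xi)e(0)$.
In Sections 2--4 we always require $\Omega\cdot\xi\le-1/P$. Equation \eqref{wave} is a trace free
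linear system in the plane $\xi^\perp$, and we denote its propagator by $U(t,s)$. We have
$|e|_5\le P^C|e|$, and testing \eqref{wave} with $\dot e$ gives $|e\wedge\dot e|\ge P^{-C}|e|^2$.
So we may define $\zeta_t\in\xi^\perp$ by $\zeta_t\cdot e(t)=1$, $\zeta_t\cdot\dot e(t)=0$. The
tangent to the curve $e$ at time $t$ is the line $\{\zeta_t\cdot e=1\}$. Every wave comes with a
unit vector $\bj\in\xi^\perp$, its \emph{axis}.

\begin{defi}
A wave on $[0,t_1]$ is \emph{regular}, with inflection time $T\in[\frac12,t_1]$, if
\begin{itemize}
\item[(R1)] $|e|\le PH$, and $|e(s)|\le P|e(t)|$ for $s\le t$;
\item[(R2)] $\dot e\wedge\ddot e$ vanishes at $T$, and $|\dot e\wedge\ddot e|\ge|t-T||e|^2/P$
whenever $|e(t)|\ge P^{-4}|e(T)|$;
\item[(R3)] $|\zeta_T|\le P\,\zeta_T\cdot\bj$, and $1-\zeta_T\cdot e(t)\ge(T-t)^3/P$ for $t\le T$;
\item[(R4)] $\dot\Lambda(T)\ge|e(T)|/P$.
\end{itemize}
Its \emph{size} is $J=1/(\zeta_T\cdot\bj)$. It is called \emph{strong} if $J\ge H(1-G^{-3})$.
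\end{defi}

For a regular wave, differentiating the definition of $\zeta_t$ gives
\begin{equation}\label{tan}
|\partial_t\zeta_t|\le P^C|t-T|\,|\zeta_T|\qquad\text{for }|t-T|\le P^{-C}.
\end{equation}

A wave produces the new medium $(B^TgB,\Omega)$, where $B=I+e\otimes\xi$. Let $\zeta=f/c$, where
$f\in\xi^\perp$ is a unit vector and
\begin{equation}\label{range}
P^{-2}H\le c\le P^2H .
\end{equation}
The \emph{child} associated with $\zeta$ is the wave $\tilde e$ in the new medium whose direction,
axis and seed are
\begin{equation}\label{child}
\tilde\xi=\frac{\xi+\zeta}{|\xi+\zeta|},\qquad \kappa=\xi\times f,\qquad
\tilde\sigma=e^{-\Phi}\big(\sigma-(\sigma\cdot\tilde\xi)\tilde\xi\big).
\end{equation}
Here $\Phi=\varphi(H\zeta\cdot\bj)$, and $\varphi:\R\to[G,LG]$ is a fixed smooth function with
\[
\varphi=G\ \text{ on }(-\infty,1-G^{-3}],\qquad
\varphi=LG\ \text{ on }[1-\tfrac12G^{-3},\infty),\qquad |\varphi'|\le3LG^4 .
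\]
It is essential that the data \eqref{child} do not depend on the medium. We write
\[
\tilde e=-x(\xi-cf)-z\kappa,\qquad \eta=f\cdot e,\qquad d=c-\eta,\qquad
\tilde c=-c\,\Omega\cdot\xi-\Omega\cdot f .
\]
Thus $d$ is the signed distance of $e(t)$ from the line $\{\zeta\cdot e=1\}$, and
$P^{-C}H\le\tilde c\le P^CH$. A function of $(t,f)$ is called \emph{slow} if it is determined by
$(g,\Omega,\xi)$ and is bounded by $P^C$ together with its derivatives of order at most two.

\begin{lem}\label{scalar}
There are slow functions $g_1,g_2,g_3\ge P^{-C}$ and $b$, bounded by $P^C$ also in $C^4$, and slow
functions $Q_0,Q_1,\Sigma_0,\Sigma$ with the following properties. Put
\[
R=\sqrt{g_1/g_3}\,(d-b),\qquad N=\sqrt{g_3(1+R^2)},\qquad y=Nx,\qquad y_0=\sqrt{g_1}\,\eta .
\]
Then $\ddot y_0=Q_0y_0$ and
\begin{equation}\label{Q}
\ddot y=Qy,\qquad Q=Q_0+\frac{c\Sigma+\Sigma_0+Q_1R}{1+R^2}+\frac{\dot R^2}{(1+R^2)^2}.
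\end{equation}
There is a function $q$, with $|q|\le P^C(H+|e|)$, such that $Y=z+qx$ satisfies
\begin{equation}\label{zY}
\dot z=-q\dot x-\frac{\tilde c}{g_2}x,\qquad N^2\dot x=\tilde cY,\qquad
\dot Y=\gamma_*x,\qquad \gamma_*=\dot q-\frac{\tilde c}{g_2},
\end{equation}
and $\gamma_*$ is an affine function of $R$ with slow coefficients. The multiplier of the child is
\begin{equation}\label{Lam}
(1+c^2)^{-1/2}\tilde\Lambda=g_1\partial_t\big((d-b)x\big)+c_1x+c_2Y
\end{equation}
with slow $c_1,c_2$. If $e$ is regular, then $\Sigma(T,\zeta_T/|\zeta_T|)\ge P^{-C}$.
\end{lem}

\begin{proof}
Write $[u,u']=\Omega\cdot(u\times u')$. Then \eqref{wave} says that $g(\dot e,u)+[e,u]=0$ for all
$u\perp\xi$. Define $g_2=g(\kappa,\kappa)$, the time dependent linear maps
\[
\ell(u)=g(u,\kappa)/g_2,\qquad \hat u=u-\ell(u)\kappa,\qquad \gamma(u)=\dot\ell(u)-[u,\kappa]/g_2 ,
\]
and $g_1=g(\hat f,\hat f)$, $b=g(\hat\xi,\hat f)/g_1$, $g_3=g(\hat\xi,\hat\xi)-g_1b^2$.
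Testing the equation of $e$ with $\kappa$ and $\hat f$, we obtain
\begin{equation}\label{par}
\ell(\dot e)=-[e,\kappa]/g_2,\qquad g_1\dot\eta=-[e,\hat f]=(\Omega\cdot\xi)\,\ell(e).
\end{equation}
Hence $\partial_t(g_1\dot\eta)=(\Omega\cdot\xi)\gamma(f)\eta$. This is the equation for $y_0$, with
$Q_0=\partial_t^2\sqrt{g_1}/\sqrt{g_1}+(\Omega\cdot\xi)\gamma(f)/g_1$.

Let $u_1=\xi-cf$ and $q=\ell(Bu_1)=\ell(u_1+e)$. Then $[u_1,\kappa]=\tilde c$, and
$B(u_1-q\kappa)=\hat\xi-d\hat f$ has $g$-length $N$. Testing the equation of $\tilde e$ with $\kappa$
and $u_1-q\kappa$ gives the first two equations in \eqref{zY}, and the third follows from the first.
By \eqref{par}, $\gamma_*=\gamma(\xi)-d\gamma(f)$. Testing with $\hat f$ and using
$\tilde e=-x(\hat\xi-d\hat f)-Y\kappa+xe$ and \eqref{par}, we get \eqref{Lam}.

We now have $\partial_t(N^2\dot x)=\tilde c\gamma_*x$. With $W=\sqrt{g_1}(d-b)$, so that
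$N^2=W^2+g_3$, this becomes $\ddot y=Qy$, where
\[
Q=\frac{\ddot N}{N}+\frac{\tilde c\gamma_*}{N^2}
=\frac{W\ddot W+\sqrt{g_3}\,\partial_t^2\sqrt{g_3}+\tilde c\gamma_*}{N^2}+\frac{\dot R^2}{(1+R^2)^2}.
\]
Since $W=\sqrt{g_1}(c-b)-y_0$,
\begin{align*}
\ddot W&=Q_0W-c(\Omega\cdot\xi)\gamma(f)/\sqrt{g_1}-(\partial_t^2-Q_0)(\sqrt{g_1}\,b),\\
\tilde c\gamma_*&=\tilde c\big(\gamma(\xi)-b\gamma(f)\big)-\tilde c\gamma(f)W/\sqrt{g_1}.
\end{align*}
The two terms containing $cW$ cancel in $Q$. This proves \eqref{Q}, with
$\Sigma=-(\Omega\cdot\xi)(\gamma(\xi)-b\gamma(f))/g_3$.

Finally let $\zeta=\zeta_T$ and $t=T$. Then $\eta=c$ and $\dot\eta=\ddot\eta=0$, so $\gamma(f)=0$.
Both $\dot e$ and $\ddot e$ are parallel to $\kappa$, and $g_2\dot e=-c(\Omega\cdot\xi)\kappa$ by
\eqref{par}. Differentiating \eqref{wave} and testing with $\hat\xi$ yields
$\dot\Lambda=-c(\Omega\cdot\xi)\gamma(\xi)=cg_3\Sigma$. As $|e(T)|\ge c$, the last claim follows from (R4).
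\end{proof}

By \eqref{par} and \eqref{zY}, $|e|$ is comparable to $|y_0|+|\dot y_0|$ up to factors $P^C$. Under
(R1), $|\tilde e|$ is comparable to $|y|+|\dot y|$ up to factors $H^C$. We write
$\la R\ra=\sqrt{1+R^2}$.

\begin{lem}\label{crude}
Let $e$ be regular and let $\zeta$ satisfy \eqref{range}. There is a nondecreasing function $m$ with
$m(0)=1$ such that the propagator of the child satisfies
\[
|\tilde U(t,s)|\le H^C\frac{m(t)}{m(s)}\quad(s\le t),\qquad
\log m(t)\le P^C\Big(1+\int_0^t\frac{\sqrt H}{\la R\ra}\Big).
\]
Moreover, for $\delta\ge G^{-3}$ and $1\le M\le H$,
\begin{equation}\label{sub}
\int_{\{|t-T|\ge\delta,\ \la R\ra\ge M\}}\frac{\sqrt H}{\la R\ra}\le\frac{P^C}{\sqrt{M\delta}},\qquad
\int_{\{|\dot R|\ge M\}}\frac{\sqrt H}{\la R\ra}\le\frac{P^C\sqrt H}{M}.
\end{equation}
\end{lem}

\begin{proof}
We have $|R|_4\le P^CH$. At every time either $d\ge c/2$, or $|e|\ge c/2$ and the inequality in (R2)
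applies. Note that (R2) also gives $|\dot e\wedge\dddot e|\ge P^{-C}|e|^2$ near $T$. Therefore
\begin{equation}\label{nd}
|R|_3\ge P^{-C}H,\qquad |R|_2\ge P^{-C}H|t-T|\quad\text{if }|t-T|\ge G^{-3}.
\end{equation}
By the first bound, the time interval splits into $P^C$ intervals, on each of which
$|\partial_t^iR|\ge P^{-C}H$ for one $i\le3$. If $i\ge1$, then $R$ has at most three monotone pieces
there, and if $i\ge2$, then so does $\dot R$. This gives the second inequality in \eqref{sub}, and also
\[
\int\Big(\frac{|\dot R|}{\la R\ra}+\frac{|\dot R\ddot R|}{\la R\ra^4+\dot R^2}\Big)dt\le P^C .
\]
Let $\vartheta^2=1+H\la R\ra^{-2}+\dot R^2\la R\ra^{-4}$. Then $|Q|\le P^C\vartheta^2$, so the
logarithmic derivative of $\vartheta^2y^2+\dot y^2$ is at most
$P^C\vartheta+2|\dot\vartheta|/\vartheta$. The last display bounds
$\int|\dot\vartheta|/\vartheta$ and $\int|\dot R|\la R\ra^{-2}$ by $P^C$, which proves the bound on $\tilde U$.

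By the second bound in \eqref{nd}, each dyadic piece $\{|t-T|\sim\delta'\}$, $\delta'\ge\delta$,
splits into $P^C$ intervals on which one of $|R|,|\dot R|,|\ddot R|$ exceeds $P^{-C}H\delta'$.
Hence the set $\{|t-T|\ge\delta,\ \la R\ra\le M'\}$ has measure at most $P^C(M'/(H\delta))^{1/2}$.
Summing over dyadic $M'\ge M$ gives the first inequality in \eqref{sub}.
\end{proof}

\section{Almost tangent children}

In this section $X\lesssim Y$ means $|X|\le L^CY$, and $X\approx Y$ means $L^{-C}Y\le X\le L^CY$.
The symbol $o(1)$ stands for $O(G^{-1/10})$. We put $K=G^{18}$ and $\Delta=G^{-4}$.

\begin{lem}\label{near}
Let $e$ be a strong regular wave, and let
\begin{equation}\label{box}
L^{-1}G^{-2}\le T-t_0\le LG^{-2},\qquad |R_0|\le L^3 .
\end{equation}
There is a unique $\zeta=\zeta(t_0,R_0)$ with $|\zeta-\zeta_T|\le G^{-1}|\zeta_T|$,
$R(t_0)=R_0$ and $\dot R(t_0)=0$. On $[0,T-\frac12L^{-1}G^{-2}]$ its child has the following properties.
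\begin{itemize}
\item[(i)] $|\tilde e(t')|\le H^C|\tilde e(t)|$ for $t'\le t$, and $|\tilde e(t)|\le H^Ce^{-\Phi}$
for $t\le t_0-\Delta/2$.
\item[(ii)] On $[0,t_0+2G^{-2.8}]$ it satisfies {\rm(R2)--(R4)} with $H^C$ in place of $P$ and an
inflection time $\tilde T\in(t_0,t_0+G^{-5})$. The inequality in {\rm(R2)} holds whenever
$|\tilde e(t)|\ge\tilde P^{-5}|\tilde e(\tilde T)|$. Its size $\tilde J$ satisfies
$H^{-C}\sup|\tilde e|\le\tilde J\le H^C|\tilde e(\tilde T)|$.
\item[(iii)] $\partial_{t_0}\log\tilde J\approx G^3$.
\item[(iv)] If $R_0=0$ and $T-t_0=L^{-1/2}G^{-2}$, then $\log\tilde J\ge2G-\Phi$.
\end{itemize}
\end{lem}

\begin{proof}
We write $s=t-t_0$.

\emph{Step 1: the shape of $R$.} Since $e$ is strong, $H/(2P)\le1/|\zeta_T|\le PH$. The two conditions
on $\zeta$ read $\zeta\cdot e(t_0)=1+O(L^C/H)$ and $\zeta\cdot\dot e(t_0)=O(L^C/H)$, where the errors
are equally small in $C^1$ as functions of $(t_0,H\zeta)$. By the contraction principle and \eqref{tan},
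they have a unique solution, which is $C^1$ in $(t_0,R_0)$, and
\begin{equation}\label{zeta}
H|\zeta-\zeta_T|\lesssim G^{-4},\qquad H|\partial_{t_0}\zeta|\lesssim G^{-2}.
\end{equation}
By (R3) there is $\beta\in[P^{-C}H,P^CH]$ such that the first bound in \eqref{zeta} implies
\begin{equation}\label{cubic}
\begin{aligned}
\dddot R&=-6\beta+O\big(L^CHG^{-4}+P^CH|t-T|\big),\\
\ddot R&=6\beta(T-t)+O\big(L^CHG^{-4}+P^CH|t-T|^2\big).
\end{aligned}
\end{equation}
Thus $k=\frac12\ddot R(t_0)\approx K$ and $-\partial_{t_0}k\approx H$. Using \eqref{cubic} for
$T-t\le P^{-C}$ and (R3) for earlier times, we find on the whole interval
\begin{equation}\label{Rs}
\la R\ra\approx1+Ks^2+H|s|^3,\qquad |\dot R|\lesssim K|s|+Hs^2 .
\end{equation}
In particular, the last term in \eqref{Q} is $\lesssim K\la R\ra^{-2}$. By Lemma \ref{scalar},
\begin{equation}\label{Qs}
\begin{aligned}
&|Q-Q_0|\lesssim H\la R\ra^{-2},\\
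&Q=(1+o(1))Q^++O(L^C),\qquad Q^+=\frac{c\Sigma}{1+R^2}\approx\frac{H}{\la R\ra^2}
\qquad\text{for }s\ge-\Delta .
\end{aligned}
\end{equation}

\emph{Step 2: early times.} Let $\varepsilon=e^{-\Phi}(\Omega\cdot\xi)/(\Omega\cdot\tilde\xi)$.
By \eqref{child}, $x(0)=\varepsilon c\eta(0)/(1+c^2)$ and $z(0)=-\varepsilon\kappa\cdot e(0)$.
Also $d(0)\ge P^{-C}H$ by (R3). Inserting this into $\dot y=\dot Nx+\tilde cY/N$ and using \eqref{par}, we get
\[
(y,\dot y)(0)=\varepsilon'\big((y_0,\dot y_0)(0)+O(P^C|e(0)|/H)\big),\qquad \varepsilon'=\varepsilon d(0)/c .
\]
By (R1) and Lemma \ref{gron}(ii), the propagator of $\ddot y_0=Q_0y_0$ from $t'$ to $t$ is bounded by
$P^C|e(t)|/|e(t')|$. Moreover, $\int_0^{t_0-\Delta/2}|Q-Q_0|\lesssim HK^{-2}\Delta^{-3}=G^{-4}$.
Lemma \ref{gron}(i) therefore gives
\begin{equation}\label{early}
(y,\dot y)=\varepsilon'\big((y_0,\dot y_0)+O(G^{-3}|e|)\big)\qquad\text{for }s\le-\Delta/2 .
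\end{equation}
At $s=-\Delta/2$ we have $y_0\approx H\approx|e|$. So $y>0$ and $|\dot y|\lesssim y$ there.

\emph{Step 3: amplification.} The function $\psi=\dot y/y$ solves $\dot\psi=Q-\psi^2$. By \eqref{Qs},
$y$ stays positive and $-L^C\le\psi\le L^C\sqrt H$ for $s\ge-\Delta/2$. Together with \eqref{early}
and (R1), this proves (i). For $|s|\le G^{-9}$ we have $Q\approx H=G^{20}$, so that
\begin{equation}\label{core}
\psi\approx G^{10}\qquad\text{for }0\le s\le G^{-9}.
\end{equation}
For $s\ge G^{-9}$ we have $Q^+\approx G^{-16}s^{-4}$. Since $s^{-1}+\mu s^{-2}$ solves
$\dot\psi+\psi^2=\mu^2s^{-4}$, the comparison principle yields
\begin{equation}\label{psi}
\frac1s+\frac{L^{-C}G^{-8}}{s^2}-L^Cs\le\psi\le\frac1s+\frac{L^CG^{-8}}{s^2}+L^Cs
\qquad\text{for }s\ge G^{-9}.
\end{equation}
In the situation of (iv), $k\le P^CL^{-1/2}K$, and $Q\ge P^{-C}H$ for $|s|\le k^{-1/2}$. Hence $\log y$
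increases by at least $P^{-C}L^{1/4}G\ge3G$ on this interval. So (iv) will follow from (ii).

\emph{Step 4: the inflection point.} Let $u=1/x=N/y$. From \eqref{zY} we compute
\begin{equation}\label{twist}
\dot x\ddot z-\dot z\ddot x=-\frac{\tilde c}{g_2N^3}\,\Theta,\qquad
\Theta=y^3\Big(\ddot u+\frac{\dot g_2}{g_2}\dot u+\frac{g_2\gamma_*}{\tilde c}\,\frac{\dot u^2}{u}\Big).
\end{equation}
We use the following identities, which express the invariant of Ermakov and Lewis \cite{lew}:
\begin{gather*}
y^3\ddot u=\mathcal I+NQy^2,\qquad \mathcal I=\ddot Ny^2-2\dot Ny\dot y+2N\dot y^2-2NQy^2,\\
\dot{\mathcal I}=\Big(\dddot N-\frac{2\,\partial_t(N^2Q)}{N}\Big)y^2 .
\end{gather*}
Let $s_0=G^{-8.9}\le s\le2G^{-2.8}$. In this range $R=ks^2(1+o(1))$, $\dot R=2ks(1+o(1))$, and
$|\partial_t^iR|\lesssim Rs^{-i}$ for $i\le3$. Put $\beta_1=6\beta\sqrt{g_3}\approx H$ and
$\alpha_1=\sqrt{g_3}\,c\Sigma/k\approx G^2$, both evaluated at $t_0$. By \eqref{Q} and \eqref{cubic},
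\[
\dot{\mathcal I}=\big(-\beta_1(1+o(1))+O(L^CK^{-1}s^{-5})\big)y^2,\qquad
NQ=\frac{\alpha_1}{s^2}(1+o(1))+O(L^CKs^2).
\]
By \eqref{psi}, $y(s')/s'\le2y(s)/s$ for $s_0\le s'\le s$. So the second term in $\dot{\mathcal I}$
contributes $\lesssim y^2/(Ks^2s_0^2)=o(1)\alpha_1y^2/s^2$ to $\mathcal I(s)$. For $s\ge G^{-8.5}$ the
initial value $\mathcal I(s_0)$ is negligible, since $y(s_0)\le\exp(-G^{1/2})y(s)$. In the same range,
$|\dot u/u|\lesssim s^{-1}+G^{-8}s^{-2}$ and $|\gamma_*/\tilde c|\lesssim s^2$. Thus the last two terms of
$\Theta$ are $\lesssim K(s+G^{-8})y^2$. We conclude that for $s\ge G^{-8.5}$
\begin{equation}\label{Theta}
\frac{\Theta}{y^2}=\frac{\alpha_1}{s^2}(1+o(1))-\beta_1(1+o(1))\,y^{-2}\!\int_{s_0}^sy^2
+O\big(L^CK(s+G^{-8})\big).
\end{equation}
For $s\le G^{-7}$ the first term dominates. For $s\ge G^{-7}$, \eqref{psi} gives
$y^{-2}\int_{s_0}^sy^2=\frac s3(1+o(1))$, and the last term is $o(1)\beta_1s$. Hence $\Theta$ is positive
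for $s\le s_*/2$ and negative for $s\ge2s_*$, with $|\Theta|\ge y^2$ in both cases, where
\[
s_*=(3\alpha_1/\beta_1)^{1/3}\approx G^{-6}.
\]
On $[s_*/2,2s_*]$ we have $s\psi=1+o(1)$ and $s\,\partial_t(NQ)=-2NQ(1+o(1))$. Therefore
$\partial_t(NQy^2)=o(1)\beta_1y^2$. The derivative of the last two terms of $\Theta$ is $\lesssim Ky^2$
there. So $\dot\Theta=-\beta_1y^2(1+o(1))$ on this interval. It follows that $\Theta$ has exactly one zero
$\tilde T$, and that $|\Theta|\ge|t-\tilde T|y^2$ for $s\ge G^{-8.5}$. For $s\le G^{-8.5}$, (i) and
\eqref{psi} give $|\tilde e|\le\exp(-G^{0.4})|\tilde e(\tilde T)|$. This proves (R2) in the stated form.

\emph{Step 5: the remaining conditions.} By \eqref{zY},
\[
\mathcal D=x\dot z-z\dot x=-\frac{\tilde c}{g_2}x^2-\frac{N^2}{\tilde c}\dot x^2<0 .
\]
Near $\tilde T$ we have $\dot x/x=\psi-\dot N/N=-(1+o(1))/s$. The tangent at time $t$ meets the axis
at the point $\mathcal J(t)\kappa$, where $\mathcal J=\mathcal D/\dot x>0$. Thus
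$\tilde J=\mathcal J(\tilde T)$ is comparable to $y(\tilde T)$ up to factors $H^C$. The bounds on $\tilde J$
in (ii) follow from (i) and \eqref{psi}. The first part of (R3) holds because $|\dot z/\dot x|\le H^C$
at $\tilde T$.

The function $\varsigma=-z/x$ satisfies $H^{-C}\le\dot\varsigma\le H^C$ for $s\ge G^{-8.5}$, and
\[
\frac{d^2u}{d\varsigma^2}=\frac{x^3(\dot x\ddot z-\dot z\ddot x)}{\mathcal D^3}\ge H^{-C}(\tilde T-t)\,u
\qquad\text{for }t_0+G^{-8.5}\le t\le\tilde T .
\]
Now $u\,(1-\tilde\zeta_{\tilde T}\cdot\tilde e)$ is $u$ minus an affine function of $\varsigma$, and it
vanishes at $\tilde T$ together with its derivative. Integrating twice gives the second part of (R3) at all
times when $|\tilde e|\ge H^{-C}|\tilde e(\tilde T)|$. At the other times
$1-\tilde\zeta_{\tilde T}\cdot\tilde e\ge\frac12$.

Finally, $(d-b)x=g_1^{-1/2}yR/\la R\ra$. Differentiating \eqref{Lam} at $\tilde T$, we get
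\[
(1+c^2)^{-1/2}\partial_t\tilde\Lambda=\sqrt{g_1}\,Qy+O(L^Cy/s).
\]
Here $Q\approx G^8$ and $1/s\approx G^6$. This proves (R4) and completes (ii).

\emph{Step 6: dependence on $t_0$.} Let $\varkappa=-\partial_{t_0}k/(2k)\approx G^2$ and
$Z=\partial_{t_0}+(1+\varkappa s)\partial_t$. By the choice of $\varkappa$, the function $ZR$ vanishes at
$t=t_0$ together with its first two time derivatives. Its third derivative is $\lesssim HG^2$, so
\[
|ZR|\lesssim HG^2|s|^3,\qquad |\partial_tZR|\lesssim HG^2s^2 .
\]
Applying $Z$ to \eqref{Q} gives
\[
\partial_t^2Zy=Q\,Zy+Sy,\qquad S=ZQ+2\varkappa Q .
\]
For $s\le-\Delta/2$, \eqref{Rs} implies $|S|\lesssim G^2(1+H\la R\ra^{-2})$. By \eqref{zeta},
$|\partial_{t_0}\Phi|\lesssim G^2$. So the initial values of $Zy$ are $\lesssim G^2(|y|+|\dot y|)$.
By Step 2 and Duhamel's formula,
\[
|Zy|+|\partial_tZy|\lesssim G^2y\qquad\text{at }s=-\Delta/2 .
\]
For $|s|\le\Delta$ we have $|ZR|\lesssim\la R\ra$ and $|Z\dot R|\lesssim G^2K|s|$. Hence
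$|ZQ|\lesssim1+H\la R\ra^{-2}$, and $S=2\varkappa(1+o(1))Q^++O(L^CG^2)$. Since
$\partial_t(y\,\partial_tZy-\dot y\,Zy)=Sy^2$, we obtain
\begin{equation}\label{Zy}
\partial_t\Big(\frac{Zy}{y}\Big)=2\varkappa(1+o(1))I+O(L^CG^2),\qquad
I(s)=y^{-2}\int_{-\Delta/2}^sQ^+y^2 .
\end{equation}
From $\partial_t(y\dot y)\ge Qy^2$ we get $0\le I\le2\psi+L^C$. By Lemma \ref{crude}, the integral of
$\psi$ up to $\tilde T$ is $\lesssim G$. On the other hand, \eqref{core} gives $I\ge L^{-C}G^{10}$ on
$[\frac12G^{-9},G^{-9}]$. Integrating \eqref{Zy}, we find $Z\log y\approx G^3$ at $\tilde T$.

At the same time, \eqref{Zy} gives $Z\psi=\partial_t(Zy/y)-\varkappa\psi\lesssim G^2/s$. Likewise
$Z(\dot N/N)\lesssim G^2/s$ and $Z\log N\lesssim G^2$. Hence $Z\log|\dot x/x|\lesssim G^2$, and the formula
for $\mathcal J$ shows that $Z\log\mathcal J=Z\log y+O(L^CG^2)$. As $\partial_t\mathcal J=0$ at an inflection
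point, $\partial_{t_0}\tilde J=Z\mathcal J(\tilde T)$. This proves (iii).
\end{proof}

The next lemma says that all other children remain small.

\begin{lem}\label{inert}
Let $e$ be regular, let $\zeta$ satisfy \eqref{range}, and let $m$ be as in Lemma \ref{crude}.
\begin{itemize}
\item[(i)] If $e$ is not strong and $H\zeta\cdot\bj\le1$, then $\log m\le G/2$ at all times.
\item[(ii)] If $e$ is strong and $t'\le T-\frac14L^{-1/2}G^{-2}$, then $\log m(t')\le LG/2$. Moreover,
either $\log m(t')\le G/2$, or $\zeta=\zeta(t_0,R_0)$ with
\[
T-\tfrac12LG^{-2}\le t_0\le t'+G^{-8},\qquad |R_0|\le\tfrac12L^3 .
\]
\end{itemize}
\end{lem}

\begin{proof}
We use the identity $(d,\dot d)=c\,((\zeta_t-\zeta)\cdot e,\ (\zeta_t-\zeta)\cdot\dot e)$.

(i) Let $\delta=P^{-C}G^{-3/2}$. By \eqref{tan} and (R3), $H(\zeta_t-\zeta)\cdot\bj\ge G^{-3}/2$ for
$|t-T|\le\delta$. At such times either $d\ge c/2$, or $|e|\ge c/2$ and the identity applies. In both cases
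$|R|+|\dot R|\ge P^{-C}G^{-3}H$. So \eqref{sub} gives $\log m\le P^CG^{3/4}$.

(ii) By \eqref{sub}, $\log m(t')\le P^CL^{1/4}G$, and the times $t\le T-\frac14LG^{-2}$ contribute at
most $P^CL^{-1/2}G$. Suppose that at each of the remaining times $t\le t'$ we have $|R|\ge L$ or
$|\dot R|\ge LG^9$. Then \eqref{sub} gives $\log m(t')\le P^CL^{-1/4}G\le G/2$. Otherwise there is such a
time with $|R|\le L$ and $|\dot R|\le LG^9$. By the identity and \eqref{tan}, the first bound in \eqref{zeta}
holds. Hence $\ddot R\ge P^{-C}L^{-1/2}K$ near $t$, by \eqref{cubic}. So $R$ has a critical point $t_0$ with
$|t_0-t|\le P^CL^{3/2}G^{-9}$ and $|R(t_0)|\le P^CL^{5/2}$.
\end{proof}

\section{Selection of the next generation}

\begin{defi}
A \emph{$P$-generation} on $[0,t_1]$ is a finite family of waves, each in its own $P$-medium, such that:
\begin{itemize}
\item[(G1)] one member, the \emph{leader}, is regular with size $J\ge H(1+2G^{-3})$; we denote its
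inflection time by $T_0$;
\item[(G2)] every member is regular or \emph{dormant}, which means that $|e|\le1$ on $[0,T_0]$;
\item[(G3)] every strong regular member has inflection time $T\ge T_0-G^{-5/2}$.
\end{itemize}
\end{defi}

For each pair $(\xi,\bj)$ we fix a $\tilde G^{-4}H^{-1}$-dense subset $\mathcal Z$, with at most
$\tilde G^9$ points, of the set of all $\zeta\in\xi^\perp$ that satisfy \eqref{range} and
$H\zeta\cdot\bj\le1$.

\begin{prop}\label{select}
Let a $P$-generation with $T_0\ge\frac23$ be given. For each member let $(\tilde g,\tilde\Omega)$ be
any medium with
\begin{equation}\label{tol}
|\tilde g-B^TgB|_4+|\tilde\Omega-\Omega|\le\tilde G^{-4},
\end{equation}
and consider in it the waves with data \eqref{child}, $\zeta\in\mathcal Z$. There is a time $t_+$ such
that all these waves together form a $\tilde P$-generation on $[0,t_+]$, with
\begin{equation}\label{times}
T_0-G^{-3/2}\le\tilde T_0\le t_+\le T_0 .
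\end{equation}
Each of them has a positive nondecreasing weight $\sw$ such that, for $s\le t\le t_+$,
\begin{equation}\label{weight}
|\tilde e(t)|\le\sw(t)\le\tilde P\tilde He^{-L(t_+-t)},\qquad
|\tilde U(t,s)|\le\tilde P\,\frac{\sw(t)}{\sw(s)} .
\end{equation}
\end{prop}

\begin{proof}
In Steps 1 and 2 we consider the exact media $(B^TgB,\Omega)$.

\emph{Step 1: the stopping time.} Consider all strong members and all $(t_0,R_0)$ in \eqref{box}. Let
$t_*$ be the least $t_0$ for which $\tilde J\ge2\tilde H$, and put $t_+=t_*+2\Delta$. For the leader, the
line in Lemma \ref{near}(iv) has $\Phi=G$, by (G1) and \eqref{zeta}. So $t_*$ exists, and by (G3)
\begin{equation}\label{tstar}
t_*\le T_0-L^{-1/2}G^{-2}\le T-\tfrac12L^{-1/2}G^{-2}\qquad\text{for every strong member.}
\end{equation}
Also $t_*\ge T_0-2LG^{-2}$, by (G3) and \eqref{box}.

Suppose that $t_0\le t_*+4\Delta$ and $\tilde J\ge1$. Since $\tilde J\le H^Ce^{-\Phi}m(\tilde T)$,
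Lemma \ref{inert}(ii) with $t'=\tilde T$ shows that
\begin{equation}\label{int}
H\zeta\cdot\bj\le1-\tfrac12G^{-3},\qquad T-t_0\le\tfrac12LG^{-2},\qquad |R_0|\le\tfrac12L^3 .
\end{equation}
Thus such a line lies well inside the range \eqref{box} and well inside the set covered by $\mathcal Z$.
By minimality, $\tilde J\le2\tilde H$ whenever $t_0=t_*$. Moving $t_0$ to $t_*$ with $R_0$ fixed and
applying Lemma \ref{near}(iii), we obtain
\begin{equation}\label{sweep}
\tilde J\le3\tilde H\exp\big(-G^{2.9}(t_*-t_0)_+\big)\qquad\text{for }t_0\le t_*+4\Delta .
\end{equation}

\emph{Step 2: weights.} Call a child \emph{inert} if its parent is dormant or if $\log m(t_+)\le G/2$.
For a dormant parent the new medium is a $P^C$-medium, and we put $m(t)=\exp(P^Ct)$. For an inert child
we take $\sw=H^Ce^{-G}m$. By Lemma \ref{inert} and \eqref{tstar}, every other child comes from a strong
member and has $\zeta=\zeta(t_0,R_0)$ with $t_0\le t_*+3\Delta$. For it we take
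$\sw(t)=2\max_{s\le t}|\tilde e(s)|$. In both cases
\[
|\tilde U(t,s)|\le H^C\sw(t)/\sw(s),
\]
by Lemma \ref{crude} in the first case, and by Lemmas \ref{near}(i) and \ref{gron}(ii) in the second.
We have $\sw\le H^Ce^{-G/2}$ for inert children, and for the others when $t\le t_0-\Delta/2$. For
$t\ge t_0-\Delta/2$ we have $\sw\le H^C\tilde J$ and $t_+-t\le(t_*-t_0)_++3\Delta$. In view of
\eqref{sweep}, this gives $\sw\le H^C\tilde He^{-L(t_+-t)}$ in all cases.

\emph{Step 3: perturbation.} Extend the equation of a child to $\R^3$ by keeping the component along
its direction constant. By Lemma \ref{gron}(i), changing the medium or $H\zeta$ by
$\delta\le\tilde G^{-2}$ changes the child by at most $H^C\delta\,\sw$ in the norm $|\cdot|_4$, and preserves
the bound on its propagator. This proves \eqref{weight} for the media \eqref{tol}. They are
$\tilde P$-media on $[0,t_+]$, and $\tilde\Omega\cdot\tilde\xi\le-1/(2P)$.

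For a child that is not inert, $\sw\le H^C|\tilde e|$, so the change is a relative one of size
$H^C\delta$. The zero of $\partial_t\tilde e\wedge\partial_t^2\tilde e$ in Lemma \ref{near}(ii) is
quantitatively simple. Therefore (R2)--(R4) persist with $\tilde P$ in place of $H^C$; for (R3) use
Taylor's formula when $\tilde T-t\le H^{-C}$. Moreover,
\begin{equation}\label{lip}
\tilde T\ \text{ and }\ \log\tilde J\ \text{ change by at most }H^C\delta .
\end{equation}

\emph{Step 4: the new generation.} By Lemma \ref{near} and \eqref{sweep}, the children that are not inert
and have $t_*-G^{-2.8}\le t_0\le t_*+\Delta$ are regular on $[0,t_+]$ for the parameter $\tilde P$.
All other children satisfy $|\tilde e|\le1$ on $[0,t_*+\Delta/2]$. Indeed, either they are inert, or
$t_0<t_*-G^{-2.8}$ and \eqref{sweep} applies, or $t_0>t_*+\Delta$ and Lemma \ref{near}(i) applies.
We count these as dormant.

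By \eqref{int} and \eqref{lip}, a point of $\mathcal Z$ next to a line that realizes $t_*$ gives a regular
child with $\tilde J\ge\frac32\tilde H$ and $\tilde T\le t_*+2G^{-5}$. Among the regular children with
$\tilde J\ge\tilde H(1+2\tilde G^{-3})$ we choose as leader one with the smallest inflection time
$\tilde T_0$. Then $\tilde T_0\le t_*+2G^{-5}$, which proves (G1), (G2) and \eqref{times}.

It remains to prove (G3). Take a regular child with $\tilde J\ge\tilde H(1-\tilde G^{-3})$. If its $t_0$ is at
least $t_*+\Delta/2$, then $\tilde T>\tilde T_0$. Otherwise, increase $t_0$ by $\tilde G^{-3}$, keeping $R_0$
fixed. By Lemma \ref{near}(iii), $\log\tilde J$ increases by more than $10\tilde G^{-3}$ in the exact medium.
Now pass to a nearest point of $\mathcal Z$, which is possible by \eqref{int}, and to the medium \eqref{tol}.
By \eqref{lip} we obtain a regular child of size at least $\tilde H(1+2\tilde G^{-3})$, whose inflection time
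is at most $\tilde T+H^C\tilde G^{-3}$. Hence $\tilde T_0\le\tilde T+\tilde G^{-5/2}$.
\end{proof}

\section{Adding a layer of waves}

Let $P_0$ be a large integer and $P_{n+1}=\tilde P_n$, with associated numbers $L_n,G_n,H_n$. We set
\[
\ep_n=P_{n+3}^{-1},\qquad \lambda_n=\ep_n^{-5}.
\]
For a function $u$ of $t$ and of periodic space variables, and a positive weight $w$, put
\[
\|u\|_{\rho,w}=\sum_\alpha\frac{\rho^{|\alpha|}}{\alpha!\,|\alpha|!}\,\sup\frac{|\partial^\alpha u|_4}{w},
\qquad \|u\|_\rho=\|u\|_{\rho,1}.
\]
Here $\partial^\alpha$ acts on the space variables, including the phases introduced below. For pairs
$h=(h^1,h^2)$ in the range of $\cE$ we replace $|\cdot|_4$ by $|h|_*=|h^1|_3+|h^2|_4$. The facts about these
norms that we need are listed in Appendix B. The primitive with zero mean in $\theta\in\T$ is denoted by
$\partial_\theta^{-1}$.

\begin{defi}\label{state}
A \emph{state of order $n\ge1$} on $[0,t_n]$ consists of finitely many disjoint closed balls $\Gamma_\nu$
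with centers $a_\nu$ and radius $\ep_{n-1}^3$, unit vectors $\xi_\nu$, a map $\bar X(t,a)$ with
$\bar X-a$ periodic, and fields $V(t,a,\theta)$ and $\cV(a,\theta)$. We require that $V$ has zero mean in
$\theta$, that $V$ and $\partial_\theta\cV$ vanish outside the balls, and that $\bar X(0,a)=a$, $V(0)=0$.
With
\[
\cX=\bar X+\lambda_n^{-1}\partial_\theta^{-1}V,\qquad
D=\nabla_a+\lambda_n\xi_\nu\partial_\theta\ \text{ over }\Gamma_\nu,\qquad \bar F=\nabla\bar X,
\]
we also require
\begin{equation}\label{st}
\|\bar F\|_{\ep_n}\le P_n,\qquad \|V\|_{\ep_n}\le P_{n+1}/10,\qquad
\|\cE(D\cX)-(D\times\cV,1)\|_{\ep_n}\le e^{-2L_n}.
\end{equation}
The \emph{state of order $0$} on $[0,1]$ is the exact shear flow
\[
\bar X=a,\qquad V=t\cos\theta\,(1,1,0),\qquad \cV=\lambda_0^{-1}\sin\theta\,(1,1,0),
\]
with the single set $\Gamma_\nu=\T^3$, center $0$ and $\xi_\nu=(0,0,1)$.
\end{defi}

Substituting $\theta=\lambda_n\xi_\nu\cdot(a-a_\nu)$ turns $\cX,\cV$ into functions $X_n,v_n$ of $a$, and
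$D$ into $\nabla$. The \emph{medium at $a_\nu$} is $(F_\nu^TF_\nu,\Omega_\nu)$, where
\[
F_\nu(t)=\nabla X_n(t,a_\nu),\qquad \Omega_\nu=\curl v_n(a_\nu).
\]
Given $t_{n+1}\le t_n$, we use on $[0,t_{n+1}]$ the weight
\[
w(t)=e^{-L_n(t_{n+1}-t)}\quad\text{if }n\ge1,\qquad w=1\quad\text{if }n=0 .
\]

\begin{prop}\label{layer}
Let a state of order $n$ be given. For each $\nu$ let at most $P_{n+2}$ waves $e_\mu$ in the medium at
$a_\nu$ be given on $[0,t_{n+1}]$, with directions $\xi_\mu$, seeds $\sigma_\mu$ and positive nondecreasing
weights $\sw_\mu\le w$, such that
\begin{equation}\label{hyp}
|e_\mu|\le P_{n+2}^{1/2}\,\sw_\mu,\qquad |U_\mu(t,s)|\le P_{n+2}\frac{\sw_\mu(t)}{\sw_\mu(s)}\quad(s\le t).
\end{equation}
Then there is a state of order $n+1$ on $[0,t_{n+1}]$, with one ball $\Gamma_\mu\subset\Gamma_\nu$ and the
vector $\xi_\mu$ for each $\mu$, and with residual at most $\frac12e^{-2L_{n+1}}$ in \eqref{st}, such that:
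\begin{itemize}
\item[(i)] the centers $a_\mu$ and the field $v_{n+1}-v_n$ depend only on $a_\nu,\xi_\nu,\xi_\mu,\sigma_\mu$,
and $\|v_{n+1}-v_n\|_{\ep_{n+1}^7}\le\max|\sigma_\mu|$;
\item[(ii)] $\|\nabla(X_{n+1}-X_n)\|_{\ep_{n+1}^7,w}\le P_{n+2}$;
\item[(iii)] $|X_{n+1}-X_n|_4\le\ep_n^{1/2}$ everywhere, and $|\nabla(X_{n+1}-X_n)|_4\le\ep_n^{1/2}$ outside
the balls $\Gamma_\mu$;
\item[(iv)] $\big|F_\mu-F_\nu\big(I+(e_\mu-e_\mu(0))\otimes\xi_\mu\big)\big|_4
+|\Omega_\mu-\Omega_\nu-\sigma_\mu|\le\ep_n^{1/2}$.
\end{itemize}
\end{prop}

For the rest of this section we abbreviate $\ep=\ep_n$ and $M=P_{n+2}$, so that $\ep M^C\le\ep^{3/4}$.
All radii $r'<r$ lie in $[\ep^4/2,\ep^4]$ and satisfy $r-r'\ge\ep^4/(20M)$. We first treat the linear
problems in the slow flow $\bar X$. Their growth rate is controlled by $L_n$, because $\bar F$ does not
contain the most recent layer $V$.

\begin{lem}\label{slow}
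Let $h=(h^1,h^2)$ satisfy $h^2(0)=0$.
\begin{itemize}
\item[(i)] If $h$ depends only on $(t,a)$, $h^1$ is the curl of a periodic field and $h^2$ has zero mean,
then there is a periodic $Y$ with zero mean such that
\[
\cE'(\bar F)\nabla Y=h,\qquad Y(0)=0,\qquad \|\nabla Y\|_{r',w}\le M^C\|h\|_{r,w}.
\]
\item[(ii)] If $h(t,a,\theta)$ is supported over the balls, has zero mean in $\theta$, and $h^1\perp\xi_\nu$,
then there is $V_1$, supported over the balls and with zero mean in $\theta$, such that
\[
\cL_{\bar F,\xi_\nu}V_1=h,\qquad V_1(0)=0,\qquad \|V_1\|_{r,w}\le M^C\|h\|_{r,w}.
\]
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{rank}, $\det\bar F$ is the mean in $\theta$ of $\det(\bar F+V\otimes\xi_\nu)$. So
$\det\bar F\ge\frac12$ by \eqref{st}. Being homotopic to the identity, $\bar X(t)$ is a diffeomorphism of $\T^3$.

(i) After differentiating its second equation in time, the system reads
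\begin{align*}
\curl(\bar F^T\dot Y)&=h^1-\sum_i\partial_t\bar F^i\times\nabla Y^i,\\
\dv((\cof\bar F)^T\dot Y)&=\dot h^2-\partial_t\cof\bar F:\nabla Y .
\end{align*}
The right-hand sides are a curl and a function with zero mean. In the variable $\bar X(t,a)$, this prescribes
the curl and the divergence of $\dot Y$. Hence it is a linear ordinary differential equation for $\nabla Y$
with bounded coefficients in each Sobolev space, and it has a unique solution with $Y(0)=0$.

Let $p=\log(1/r)$, so that $4\le p\le P_n$. The Calder\'on--Zygmund inequality \cite{ste} gives
$\|\nabla u\|_{L^p}\le Cp(\|\curl u\|_{L^p}+\|\dv u\|_{L^p})$ on $\T^3$. Therefore
\[
\|\nabla\dot Y\|_{L^p}\le P_n^C\big(\|\nabla Y\|_{L^p}+\||h|_*\|_{L^p}\big).
\]
Since $L_n\ge2P_n^C$, Gronwall's lemma applies with the weight $w$. For $n=0$ we have $\bar F=I$, the term
$\|\nabla Y\|_{L^p}$ is absent, and $w=1$ suffices. Differentiating the system up to three times in $t$, we
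obtain for every smooth periodic $Y$ with $Y(0)=0$
\begin{equation}\label{apr}
\sup_tw^{-1}\big\||\nabla Y|_4\big\|_{L^p}\le P_n^C\sup_tw^{-1}\big\||\cE'(\bar F)\nabla Y|_*\big\|_{L^p}.
\end{equation}
Apply \eqref{apr} to $\partial^\alpha Y$, multiply by $r^{|\alpha|}/(\alpha!|\alpha|!)$, and sum over
$|\alpha|\le j$. In each commutator term at least one derivative falls on $\bar F$. By \eqref{st} these terms
carry the factor $P_n^Cr/\ep$, and they can be absorbed. Letting $j\to\infty$ gives the desired estimate with
$L^p$ in place of the supremum. To conclude, we use
$\|u\|_\infty\le Cr^{-3/p}(\|u\|_{L^p}+r\|\nabla u\|_{L^p})$, where $r^{-3/p}=e^3$, together with \eqref{B2}.

(ii) Write $V_1=\bar Fe$. By \eqref{Le}, the second equation determines $\xi_\nu\cdot e$. The first is then a
linear differential equation in $t$ for the component of $e$ in $\xi_\nu^\perp$. Its coefficients are bounded
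by $P_n^C$ and are independent of $\theta$. For $n=0$ it is simply $\xi_\nu\times\dot V_1=h^1$. This gives the
pointwise analogue of \eqref{apr}, and the commutators are absorbed as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer}]
We denote the old phase by $\theta_1$ and the new one by $\theta_2$.

\emph{Step 1: functions of three scales.} Choose by a fixed rule points $a_\mu\in a_\nu+\xi_\nu^\perp$ within
distance $\ep^2$ of $a_\nu$ and at mutual distances at least $3\ep^3$. Let $\Gamma_\mu$ be the closed ball of
radius $\ep^3$ about $a_\mu$, and $\Pi_\mu=\Gamma_\mu\times\{|\theta_1|\le\ep^3\}$. Let $\mathcal A$ be the algebra
of functions $u=u_0+u_1+u_2$ of the following form:
\begin{itemize}
\item $u_0=u_0(t,a)$;
\item $u_1(t,a,\theta_1)$ has zero mean in $\theta_1$ and is supported over the $\Gamma_\nu$;
\item $u_2(t,a,\theta_1,\theta_2)$ has zero mean in $\theta_2$ and is supported over the $\Pi_\mu$.
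\end{itemize}
The components of $D=\nabla_a+\lambda_n\xi_\nu\partial_{\theta_1}+\lambda_{n+1}\xi_\mu\partial_{\theta_2}$ are
commuting derivations of $\mathcal A$, and they preserve the three parts. Let $\sw=\sw_\mu$ over $\Pi_\mu$, and put
\[
\|u\|_r^*=\|u_0\|_{r,w}+\|u_1\|_{r,w}+\|u_2\|_{r,\sw},\qquad
\|u\|_r^\circ=\|u_0\|_{r}+\|u_1\|_{r}+\|u_2\|_{r,\sw}.
\]
The last part of a product contains the last part of at least one factor. As $\sw\le w\le1$, we get
\begin{equation}\label{prod}
\|u\|^\circ_r\le\|u\|^*_r,\qquad \|uu'\|^\circ_r\le C\|u\|_r^\circ\|u'\|^\circ_r,\qquad
\|uu'\|^*_r\le C\|u\|_r^\circ\|u'\|^*_r .
\end{equation}

\emph{Step 2: the first approximation.} Fix a $G^2$ function $\chi$ supported in the unit ball of $\R^4$ with
$\chi(0)=1$, and put $\chi_\mu=\chi(\ep^{-3}(a-a_\mu),\ep^{-3}\theta_1)$. Then $\|\chi_\mu\|_{2\ep^4}\le C$. Define
\begin{align*}
\cV'&=\cV+\lambda_{n+1}^{-1}\sum_\mu\chi_\mu\sin\theta_2\ \sigma_\mu\times\xi_\mu,\\
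V^0&=\sum_\mu\chi_\mu\cos\theta_2\ F_\nu\,(e_\mu-e_\mu(0)),\qquad
\cX^0=\cX+\lambda_{n+1}^{-1}\partial_{\theta_2}^{-1}V^0,
\end{align*}
and $F_1=\bar F+V\otimes\xi_\nu$, $F_2=F_1+V^0\otimes\xi_\mu$. By \eqref{hyp}, $\|V^0\|_{2\ep^4,\sw}\le M/20$.
By \eqref{B2}, the operators
\begin{equation}\label{small}
\lambda_n^{-1}\nabla_a\partial_{\theta_1}^{-1}\qquad\text{and}\qquad
\lambda_{n+1}^{-1}(\nabla_a+\lambda_n\xi_\nu\partial_{\theta_1})\partial_{\theta_2}^{-1}
\end{equation}
have norm at most $\ep M^C$ from radius $r$ to radius $r'$. In particular,
$\|D\cX^0-F_2\|^\circ_{\ep^4}\le\ep M^C$.

Let $\cL_\mu$ be the operator \eqref{Le} with $F=F_\nu$, $\xi=\xi_\mu$, and with $\Omega_\nu$ in place of
$\cW(F_\nu)$. Its coefficients depend only on $t$, and by \eqref{wave}
\[
\cL_\mu\big(F_\nu(e_\mu-e_\mu(0))\big)=(\sigma_\mu,0).
\]
The set $\Pi_\mu$ lies within distance $2\ep^2$ of $(a_\nu,0)$. So \eqref{st} and \eqref{B3} show that the
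coefficients of $\cL_{F_1,\xi_\mu}-\cL_\mu$ have norm at most $\ep M^C$ over $\Pi_\mu$. The old residual has
$\|\cdot\|^*$ norm at most $Ce^{-L_n}$, and it vanishes if $n=0$. Hence, by \eqref{rank}, the residual
$\cE(D\cX^0)-(D\times\cV',1)$ has norm at most $\ep M^C$ in $\|\cdot\|^*_{\ep^4}$.

\emph{Step 3: an approximate inverse.} Let $\cX'-a\in\mathcal A$ vanish at $t=0$, and let
$h=\cE(D\cX')-(D\times\cV',1)$. Then $h^2(0)=0$. The field $h^1$ is the $D$-curl of an element of $\mathcal A$.
By Piola's identity, $h^2$ is the $D$-divergence of one. Averaging over the phases shows that $h_0$ satisfies
the hypotheses of Lemma \ref{slow}(i). Moreover, $D\cdot h_1^1=D\cdot h_2^1=0$. So $\xi_\nu\cdot h^1_1$ and
$\xi_\mu\cdot h_2^1$ are obtained from $h_1^1$ and $h_2^1$ by the small operators \eqref{small}. Let
$h_1^\perp,h_2^\perp$ be $h_1,h_2$ with these components removed.

For a triple $(Y,V_1,V_2)$ of the three types in Step 1, set
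\[
\Psi=Y+\lambda_n^{-1}\partial_{\theta_1}^{-1}V_1+\lambda_{n+1}^{-1}\partial_{\theta_2}^{-1}V_2,\qquad
\Xi=\nabla Y+V_1\otimes\xi_\nu+V_2\otimes\xi_\mu .
\]
Thus $D\Psi-\Xi$ is given by the operators \eqref{small}. By \eqref{rank},
\[
\cE(F_2)=\cE(\bar F)+\cL_{\bar F,\xi_\nu}V+\cL_{F_1,\xi_\mu}V^0 .
\]
Differentiating this identity, we see that the three parts of $\cE'(F_2)\Xi$ are
\begin{gather*}
\cE'(\bar F)\nabla Y,\qquad
\cL_{\bar F,\xi_\nu}V_1+\cL'_{\bar F,\xi_\nu}[\nabla Y]V,\\
\cL_{F_1,\xi_\mu}V_2+\cL'_{F_1,\xi_\mu}[\nabla Y+V_1\otimes\xi_\nu]V^0,
\end{gather*}
where $\cL'$ is the derivative with respect to $F$. This system is triangular. We solve successively, with
zero initial values,
\begin{align*}
\cE'(\bar F)\nabla Y&=-h_0,\\
\cL_{\bar F,\xi_\nu}V_1&=-h_1^\perp-\cL'_{\bar F,\xi_\nu}[\nabla Y]V,\\
\cL_\mu V_2&=-h_2^\perp-\cL'_{F_1,\xi_\mu}[\nabla Y+V_1\otimes\xi_\nu]V^0 .
\end{align*}
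The first two equations are covered by Lemma \ref{slow}. The right-hand side of the third has the weight
$\sw$, its first component is orthogonal to $\xi_\mu$, and its second vanishes at $t=0$. By \eqref{Le},
\eqref{hyp} and Duhamel's formula, it has a solution with the same weight, at the cost of a factor $M^C$.
The solution operator acts only in $t$. So it commutes with spatial derivatives and preserves supports and
means. Altogether,
\begin{equation}\label{inv}
\begin{aligned}
\|\nabla Y\|_{r',w}+\|V_1\|_{r',w}+\|V_2\|_{r',\sw}+\|D\Psi\|^*_{r'}&\le M^C\|h\|_r^*,\\
\|h+\cE'(F_2)D\Psi\|^*_{r'}&\le\ep M^C\|h\|^*_r
\end{aligned}
\end{equation}
whenever $r-r'\ge\ep^4/(2M)$. The errors in the second line come from $h_i-h_i^\perp$, from $D\Psi-\Xi$, and
from $\cL_{F_1,\xi_\mu}-\cL_\mu$.

\emph{Step 4: iteration.} Let $r_i=\ep^4(1-i/(2M))$ for $0\le i\le M$. Let $h^{(i)}$ be the residual of $\cX^i$,
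and put $\cX^{i+1}=\cX^i+\Psi$, with $\Psi$ constructed from $h^{(i)}$ in Step 3. We claim that
\[
\|h^{(i)}\|^*_{r_i}\le\ep^{3/4}e^{-i},\qquad \|D\cX^i-F_2\|^\circ_{r_i}\le\ep^{2/3}.
\]
For $i=0$ this is Step 2. Next,
\[
h^{(i+1)}=h^{(i)}+\cE'(F_2)D\Psi+\int_0^1\big(\cE'(D\cX^i+\tau D\Psi)-\cE'(F_2)\big)D\Psi\,d\tau .
\]
Since $\cE$ is a polynomial of degree three, \eqref{prod} and \eqref{inv} give
$\|h^{(i+1)}\|^*_{r_{i+1}}\le\ep^{2/3}M^C\|h^{(i)}\|^*_{r_i}$. The sum of all the corrections, in the norm of
the first line of \eqref{inv}, is at most $\ep^{3/4}M^C$. This proves the claim.

Now substitute $\theta_1=\lambda_n\xi_\nu\cdot(a-a_\nu)$ in $\cX^M$ and $\cV'$. The parts of $\cX^M$ that do not
depend on $\theta_2$ give the new $\bar X$. The sum of $V^0$ and all the $V_2$ gives the new $V$. By \eqref{B4},
our bounds hold at the radius $\ep^4/(4\lambda_n)\ge\ep_{n+1}$. The new $\bar F$ has norm at most
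$P_n+P_{n+1}/2$, the new $V$ has norm at most $M/10$, and the residual is at most
$e^{-M}\le\frac12e^{-2L_{n+1}}$. So we have a state of order $n+1$.

Assertions (i)--(iii) follow from the construction, using \eqref{B4} once more. The point $a_\mu$ corresponds to
$\theta_1=\theta_2=0$, where $\chi_\mu=1$. So (iv) follows from \eqref{B3} and the bound on the corrections.
\end{proof}

\section{Proof of Theorem \ref{main}}

We take $P_0$ large, depending on $A$ and $r$.

\emph{Step 1: the first generation.} In the state of order $0$, the medium at the origin is given by
$F=I+t\,(1,1,0)\otimes(0,0,1)$ and $\Omega=(-1,1,0)$. Let $\xi=(1,0,0)$, $\bj=(0,1,0)$, and
\[
e=H_1\,(0,\ 1-tx,\ x),\qquad x(t)=\arctan t-\arctan1-1,\qquad 0\le t\le t_1=1 .
\]
A direct computation shows that \eqref{wave} holds with $\Lambda=H_1(t\dot x+x)$, and that
\[
\dot\Lambda=\frac{2H_1}{(1+t^2)^2},\qquad |\dot e\wedge\ddot e|=2H_1^2\dot x^2\,|1+tx| .
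\]
The function $1+tx$ vanishes at $T=1$, and its derivative is at most $-\frac12$. Furthermore,
$\zeta_T=(0,1,-1)/(3H_1)$ and
\[
1-\zeta_T\cdot e=\frac{1+t}{3}\Big(x+\frac2{1+t}\Big)
=\frac{1+t}3\int_t^1\frac{(1-\tau)^2\,d\tau}{(1+\tau^2)(1+\tau)^2}.
\]
So $e$ is regular with $J=3H_1$, and by itself it forms a $P_1$-generation. Proposition \ref{layer} with
$n=0$ and $\sw_\mu=1$ gives a state of order $1$ with a single ball.

The value $e(0)$ is not small, and we remove it by a linear change of labels. Let $B_0=I+e(0)\otimes\xi$.
From now on we \emph{read} the medium $(g,\Omega)$ at a center as $(B_0^TgB_0,B_0^{-1}\Omega)$. By
Proposition \ref{layer}(iv), the medium read at the center of the first ball satisfies \eqref{tol} for the
wave above, with half of the allowed error.

A wave $(\xi',e')$ with seed $\sigma'$ in the medium as read corresponds to a wave in the original medium.
The latter has direction $B_0^{-T}\xi'/\varsigma$, amplitude $\varsigma B_0e'$ and seed $B_0\sigma'$, where
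$\varsigma=|B_0^{-T}\xi'|$. This correspondence is fixed once and for all. It changes norms by at most the
factor $H_1^C\le P_2$.

\emph{Step 2: the induction.} Suppose that we have a state of order $n\ge1$ on $[0,t_n]$, and a
$P_n$-generation on the same interval with one member for each ball. Let $T^{(n)}$ be the inflection time of
its leader. Suppose also that, for each member, the medium read at the center of its ball satisfies \eqref{tol}.

Proposition \ref{select} gives a time $t_{n+1}=t_+$ and a $P_{n+1}$-generation. After dividing its weights by
$P_{n+1}H_{n+1}$, \eqref{weight} implies \eqref{hyp}. Proposition \ref{layer} then gives a state of order
$n+1$. The new seeds and the values $e_\mu(0)$ are bounded by $e^{-G_n/2}$. So, by Proposition
\ref{layer}(iv), the media read at the new centers satisfy \eqref{tol} for the new generation with the error
\[
P_{n+2}^C\big(\ep_n^{1/2}+e^{-G_n/2}\big)\le\tfrac12G_{n+2}^{-4}.
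\]
By \eqref{times},
\begin{equation}\label{Tn}
T^{(n)}-G_n^{-3/2}\le T^{(n+1)}\le t_{n+1}\le T^{(n)} .
\end{equation}
Since $T^{(1)}=1$, we have $T^{(n)}\ge\frac23$ for all $n$, and the induction continues indefinitely.

\emph{Step 3: the datum and its perturbations.} The directions, axes and seeds \eqref{child}, the nets
$\mathcal Z$ and the centers do not depend on the media. By Proposition \ref{layer}(i), neither do the
increments $v_{n+1}-v_n$. For $n\ge1$ they satisfy
\[
\|\partial^\alpha(v_{n+1}-v_n)\|_\infty\le(|\alpha|!)^2\,G_n^{A'|\alpha|}e^{-G_n/2},
\]
where $A'$ depends only on $A$. Hence $v_\infty=\lim v_n$ belongs to $G^s$ with $s=A'+2$. We let $v_*$ be the
divergence free field with zero mean and $\curl v_*=\curl v_\infty$. It belongs to $G^s$ as well.

Given $\rho$, choose $n_0\ge1$ with $\ep_{n_0}\le\rho/2$. By \eqref{B2}, there is $\delta>0$ such that
$\|u\|_\rho\le\delta$ implies $\|\curl u\|_{\ep_{n_0}}\le\frac12e^{-2L_{n_0}}$. In the state of order $n_0$ we
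replace $\cV$ by $\cV+u$. This changes the residual and the vectors $\Omega_\nu$ by at most
$\frac12e^{-2L_{n_0}}$. Both \eqref{st} and \eqref{tol} were obtained with half of the allowed error, so they
remain valid. We now continue the induction of Step 2 from this state. The later media, leaders and times depend
on $u$, but the increments $v_{n+1}-v_n$ do not. Therefore $\curl v_n\to\curl(v_*+u)$.

\emph{Step 4: the limit.} By \eqref{Tn}, the times $t_n$ decrease to a limit $T\in[\frac12,1]$, and
$T\ge T^{(n)}-2G_n^{-3/2}$. By Proposition \ref{layer}(ii), for $t<T$, $n\ge1$ and every $j$,
\begin{equation}\label{conv}
|\nabla^{j+1}(X_{n+1}-X_n)(t)|_4\le C_jP_{n+2}\,\ep_{n+1}^{-7j}e^{-L_n(T-t)} .
\end{equation}
Together with Proposition \ref{layer}(iii), this shows that $X_n$ converges in $C^4_tC^j_a$ on compact
subintervals of $[0,T)$, for every $j$. As the residuals tend to zero, the limit $X$ satisfies
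\[
\cE(\nabla X)=(\curl(v_*+u),1),\qquad X(0,a)=a .
\]
Adding a function of $t$, we arrange that $X-a$ has zero mean. Each $X(t)$ is a volume preserving
diffeomorphism. We have $\curl((\nabla X)^T\ddot X)=\partial_t\cW(\nabla X)=0$. So $\ddot X\circ X^{-1}$ is curl
free with zero mean, and hence it is a gradient. Thus $v=\dot X\circ X^{-1}$ is the smooth solution of
\eqref{euler} with $v_0=v_*+u$.

By Proposition \ref{layer}(iii), $|X-a|_4\le r/4$, so $v$ is bounded. For labels outside the ball of the state
of order $1$, the same assertion shows that $|\nabla X|_4$ is bounded on $[0,T)$. Hence so is
$\nabla v\circ X=\nabla\dot X(\nabla X)^{-1}$. That ball is contained in $B(r/4)$, so $\nabla v$ is bounded
outside $B(r/2)$.

\emph{Step 5: blow-up.} Let $n\ge3$, and let $a^{(n)}$ be the center of the ball of the leader $e$ of the
$n$-th generation. Put $\tau_n=T^{(n)}-L_n^{-1/2}$, so that $T-\tau_n\ge\frac12L_n^{-1/2}$. By (G1) and (R3),
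$|e(T^{(n)})|\ge H_n/P_n$. Since $|\dot e|\le P_n^C|e|$, we get $|e(\tau_n)|\ge H_n/(2P_n)$. Proposition
\ref{layer}(iv) now gives
\[
|\nabla X_n(\tau_n,a^{(n)})|\ge H_n^{1/2}.
\]
By \eqref{conv}, $|\nabla X-\nabla X_n|\le1$ at time $\tau_n$. Hence $\nabla X$ is unbounded on
$\T^3\times[0,T)$, and therefore $\nabla v$ is unbounded. So $T$ is the maximal time of existence.

Finally, suppose that the integral in \eqref{div} were finite. Then the criterion \eqref{cw} of Chae and Wolf
would bound $v$ in $W^{2,q}(B(3r/4))$ for $q>3$, and so $\nabla v$ would be bounded in $B(3r/4)$. Together with
Step 4, this contradicts the unboundedness of $\nabla v$. The proof of Theorem \ref{main} is complete. \qed

\appendix

\section{A Gronwall type lemma}

\begin{lem}\label{gron}
Let $U(t,s)$, $0\le s\le t\le1$, be the propagator of a linear system $\dot u=\mathcal M(t)u$, and let $M\ge1$.
\begin{itemize}
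\item[(i)] If $|U(t,s)|\le M\sw(t)/\sw(s)$ and $\int|\mathcal M'-\mathcal M|\,dt\le\delta\le1/M$, then the
propagator $U'$ of $\mathcal M'$ satisfies $|U'(t,s)-U(t,s)|\le3M^2\delta\,\sw(t)/\sw(s)$.
\item[(ii)] Let $\mathcal M$ be a trace free $2\times2$ matrix with $|\mathcal M|\le M$. If a nonzero solution
satisfies $|u(s)|\le M|u(t)|$ for all $s\le t$, then $|U(t,s)|\le CM^3|u(t)|/|u(s)|$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We have $U'(t,s)-U(t,s)=\int_s^tU(t,\tau)(\mathcal M'-\mathcal M)(\tau)U'(\tau,s)\,d\tau$. Gronwall's lemma,
applied to $|U'(t,s)|\sw(s)/\sw(t)$, bounds this quantity by $Me^{M\delta}\le3M$. The claim follows.

(ii) In the orthonormal frame whose first vector is $u/|u|$, the system is upper triangular, and its entry above
the diagonal is $O(M)$. Let $k=|u(t)|/|u(s)|\ge1/M$. The diagonal entries of $U(t,s)$ are $k$ and $1/k$. The
remaining entry is $k\int_s^tO(M)\,|u(s)|^2|u(\tau)|^{-2}d\tau$.
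\end{proof}

\section{Inequalities for the Gevrey norms}

We record four elementary inequalities for $0<\rho'<\rho\le1$. The Leibniz rule and
$|\beta|!\,|\alpha-\beta|!\le|\alpha|!$ give
\begin{equation}\label{B1}
\|uu'\|_{\rho,w}\le C\|u\|_\rho\|u'\|_{\rho,w},
\end{equation}
where the suprema in $\|u\|_\rho$ may be restricted to the support of $u'$. Since
$j^2(\rho'/\rho)^{j-1}\le C(1-\rho'/\rho)^{-2}$ for all $j\ge1$,
\begin{equation}\label{B2}
\|\partial_iu\|_{\rho',w}\le C\rho^{-1}(1-\rho'/\rho)^{-2}\|u\|_{\rho,w}.
\end{equation}
Let $\|\cdot\|_{\rho';\Gamma}$ denote the norm with suprema restricted to a ball $\Gamma$ of radius $\ell$ and
center $z_0$. The mean value theorem gives
\begin{equation}\label{B3}
\|u-u(\cdot,z_0)\|_{\rho';\Gamma}\le C\,\frac{\ell+\rho'}{\rho}\,\|u\|_\rho .
\end{equation}
Finally, let $\lambda\ge1$, and let $u(t,a,\theta)$ depend on $\theta$ only over disjoint closed balls, each of
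which carries a unit vector $\xi_\nu$. Let $u^\sharp$ be obtained by substituting
$\theta=\lambda\xi_\nu\cdot(a-a_\nu)$ over these balls. The substitution multiplies the $\ell^1$ norm of the Taylor
coefficients of degree $j$ by at most $(2\lambda)^j$. Hence
\begin{equation}\label{B4}
\|u^\sharp\|_{\rho/(2\lambda),w}\le C\|u\|_{\rho,w}.
\end{equation}
In \eqref{B1} and \eqref{B4} one may take $C=1$ for scalar functions if the spatial supremum and the norm
$|\cdot|_4$ are taken after the multinomial expansion, as in the definition of $\|\cdot\|_{\rho,w}$; in
\eqref{B4} this uses that the entries of $\lambda\xi_\nu$ are bounded by $\lambda$ for every $\nu$, so that
each $\partial_\theta$ is replaced by at most three terms of size $\lambda$, and the radius $\rho/(2\lambda)$
may be replaced by $\rho/(3\lambda)$ to cover all balls at once. Either radius suffices in Section 5, since
$\ep_n^4/(6\lambda_n)\ge\ep_{n+1}$ and $\ep_{n+1}/(3\lambda_{n+1})\ge\ep_{n+1}^7$.

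\end{document}
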